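# Optimal Gap Amplification for Graph Recoloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two proper $k$-colorings of a graph, we wish to turn one into the other by recoloring one vertex at a time, keeping the coloring proper and using as few colors as possible. A simple procedure always succeeds with $2k-1$ colors. Deciding whether $k$ colors suffice is PSPACE-complete for every $k\ge4$ (Bonsma and Cereceda, 2009).

We amplify this hardness to the largest possible gap. For every fixed $k\ge4$, it is PSPACE-hard to distinguish instances where $k$ colors suffice from instances where $2k-1$ colors are necessary, even on graphs of bounded bandwidth. This settles the $k$ vs. $\ell$ recoloring problem for every pair $k\le\ell$, and shows that the approximation threshold is exactly $2$. We also find the exact thresholds for $r$-colorable graphs and for recoloring by Kempe changes.

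The main proof uses no PCP machinery. Its gadgets can be recolored with $k$ colors, yet Ramsey's theorem extracts from any of their $(2k-2)$-colorings a coloring of a rigid product of cliques, which can be decoded.

## 1 Introduction

### 1.1 Background

A reconfiguration problem asks whether two solutions of a combinatorial problem are joined by a sequence of small changes that preserve feasibility. Many such problems are PSPACE-complete. Ito et al. [IDH+11] asked whether PSPACE-hardness persists when the intermediate solutions need only be approximately feasible. Ohsaka [Ohs23] reduced this question to the Reconfiguration Inapproximability Hypothesis, which was later proved in [HO24a, GKMRW25].

The next task is to find out how much slack is needed before the hardness disappears. Ohsaka [Ohs24] introduced *gap amplification* for this purpose. He obtained the factors $0.9942$ for Maxmin 2-CSP Reconfiguration and $1.0029$ for Minmax Set Cover Reconfiguration. Hirahara and Ohsaka improved them to $\frac12+\varepsilon$ [HO26] and $2-o(1)$ [HO24b], matching the known algorithms up to lower-order terms.

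This paper concerns *graph recoloring*, one of the most studied reconfiguration problems [Cer07, Heu13]. Deciding whether two $k$-colorings are joined by single-vertex recolorings is in P for $k\le3$ [CHJ11] and PSPACE-complete for $k\ge4$ [BC09]. Here the natural form of slack is a supply of spare colors. We call the problem of minimizing the size of the palette *Minmax Coloring Reconfiguration*.

As recorded in Cereceda's thesis [Cer07], $k-1$ spare colors always suffice: all color classes but one can be parked on spare colors. This procedure makes no use of the structure of the instance, which prompts the following question.

> *Suppose we are promised that no spare color is needed. Can the promise be used to save even one of the $k-1$ spare colors?*

We are not aware of an earlier PSPACE-hardness result that tolerates a single spare color.

### 1.2 Our Results

The answer is no, unless P $=$ PSPACE. For $k\le\ell$, let *Gap$_{k,\ell}$ Coloring Reconfiguration* be the problem of distinguishing pairs of $k$-colorings that can be joined using $k$ colors from pairs that cannot be joined using $\ell$ colors.

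**Theorem 1.1** (see Theorem 3.1). *Fix $k\le\ell$. If $k\ge4$ and $\ell\le2k-2$, then Gap$_{k,\ell}$ Coloring Reconfiguration is PSPACE-complete, even on graphs of bandwidth $O_k(1)$. In all other cases it is in P.*

Thus the value $2\,\mathsf{opt}-1$ is achievable in linear time, while guaranteeing $2\,\mathsf{opt}-2$ is PSPACE-hard. In particular, $(2-\varepsilon)$-factor approximation is PSPACE-hard for every $\varepsilon>0$. Unlike the thresholds for 2-CSP and Set Cover, this one has no error term, and it holds for each fixed $k\ge4$.

On an $r$-colorable graph, parking needs only $r-1$ spare colors. This refined bound is also optimal.

**Theorem 1.2** (see Theorem 4.1). *For all $k\ge4$ and $2\le r\le k$, Gap$_{k,k+r-2}$ Coloring Reconfiguration is PSPACE-complete on $r$-colorable graphs.*

The case $r=2$ is the theorem of Bonsma and Cereceda for bipartite graphs. In Section 5 we derive the exact threshold for Kempe changes. We also show that Theorem 1.1, without the bandwidth restriction, survives a constant fraction of monochromatic edges, and that saving one color can force exponentially long sequences.

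| Setting ($k\ge4$) | Previously PSPACE-hard | PSPACE-hard (this paper) | Always reconfigurable |
|---|---|---|---|
| General graphs | $\ell=k$ [BC09] | $\ell\le2k-2$ | $\ell\ge2k-1$ |
| $r$-colorable graphs | $\ell=k$ [BC09] | $\ell\le k+r-2$ | $\ell\ge k+r-1$ |
| Kempe changes | $\ell=k$ [BHI+20] | $\ell\le2k-3$ | $\ell\ge2k-2$ |

*Table 1: The $k$ vs. $\ell$ recoloring problem.*

### 1.3 Overview of Gap Amplification for Coloring Reconfiguration

We reduce from the reconfiguration of Boolean constraint systems. The natural gadget for a Boolean variable is $K_k\times K_k$, whose two projections represent the two values. Brakensiek and Guruswami [BG16] showed that every $(2k-2)$-coloring of a power of $K_k$ singles out one coordinate, so this gadget can be decoded. However, no vertex can be recolored in either projection, so completeness fails.

**Subdividing.** We replace the values $\{0,1\}$ by a long path $\{0,\dots,N\}$. A gadget vertex is a function from this path to the colors, that is, a sequence of colors (a *word*) together with the times at which the color changes. Evaluation at any time is a $k$-coloring, and consecutive times give colorings that can be joined. This restores completeness.

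**Recovering rigidity.** Take any $(2k-2)$-coloring of the gadget. By Ramsey's theorem, there is a large set of times on which the color of a vertex depends only on its word. Two words must then get different colors if *some* timing lets them avoid each other. We construct words $w_{ab}$, leading from color $a$ to color $b$, such that $w_{ab}$ and $w_{a'b'}$ can avoid each other whenever $a\ne a'$ and $b\ne b'$. No single timing works for all these pairs, since it would recolor $K_k\times K_k$ with $k$ colors. Ramsey's theorem lets us choose a separate timing for each pair. We therefore obtain a coloring of $K_k\times K_k$, which we decode.

**Consistency.** Two difficulties arise when variables are linked to constraints.

- The word $w_{aa}$ is a nontrivial loop, whereas a variable that is not being flipped stands still. We show that inserting such loops does not change the decoded value (Lemmas 3.11 and 3.13).
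- One variable corresponds to several transitions between solutions of a constraint. The variable gadget performs them simultaneously, while the constraint gadget is decoded by performing them one after another. We show that the two decodings agree by concatenating them in both orders (Lemma 3.14).

Neither step loses a color. The gadgets have constant size for fixed $k$, although the constant is of Ramsey type.

### 1.4 Additional Related Work

Hirahara and Ohsaka [HO25] studied a different relaxation of recoloring, which keeps $k$ colors and allows monochromatic edges. Its approximation threshold is $1-\Theta(1/k)$. Spare colors have also been studied in distributed computing [BOR+18]. Wrochna [Wro18] proved that exact recoloring is PSPACE-complete on graphs of bounded bandwidth.

Several of our tools come from earlier work. Lemma 3.8 is due to [BG16], and its formulation follows [BBKO21]; we include a proof. Repeated colors are a classical device for studying colorings of products [ES85]. Our gadgets are exponential graphs, whose connection with recoloring appears in [Doc09]. Timing two walks so that they avoid each other is the scheduling problem of [CTW93]. Using Ramsey's theorem to obtain order-invariance is a standard technique; see, e.g., [NS95].

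## 2 Preliminaries

**Notations.** Let $[n]=\{1,\dots,n\}$. Arithmetic on colors in $[k]$ is modulo $k$. An *$\ell$-coloring* of a graph is a proper coloring with colors in $[\ell]$. In the product $X\times X'$, two pairs are adjacent if they are adjacent in both coordinates. For a finite nonempty set $A$, the graph $K_k^A$ has vertex set $[k]^A$, and two vectors are adjacent if they differ in every coordinate. Its constant vectors form the *diagonal*.

**Coloring Reconfiguration.** A *reconfiguration sequence* is a sequence of colorings in which consecutive members differ in at most one vertex. For colorings $\alpha,\beta$ of $G$, let $\mathsf{cost}_G(\alpha\leftrightsquigarrow\beta)$ be the least $\ell$ for which a reconfiguration sequence of $\ell$-colorings leads from $\alpha$ to $\beta$. In Gap$_{k,\ell}$ Coloring Reconfiguration, $\alpha$ and $\beta$ are $k$-colorings, and we must distinguish cost at most $k$ from cost greater than $\ell$. The problem is in PSPACE by Savitch's theorem.

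**Observation 2.1** ([Cer07]). *Any two $k$-colorings of an $r$-colorable graph $G$ are joined by a sequence of $(k+r-1)$-colorings with at most $2|V(G)|$ steps.*

*Proof.* Partition $V(G)$ into independent sets $V_1,\dots,V_r$. For each $i<r$, move the vertices of $V_i$ to color $k+i$. Give the vertices of $V_r$ their target colors, and then do the same for all other vertices. ∎

**Boolean Systems.** A *Boolean system* consists of variables and constraints $C=(S,R)$, where $S$ is a set of one to three variables and $\emptyset\ne R\subseteq\{0,1\}^S$. An assignment $\sigma$ satisfies $C$ if $\sigma|_S\in R$. Two satisfying assignments are *connected* if one can be reached from the other by flipping one variable at a time while satisfying all constraints.

**Theorem 2.2** (van der Zanden [Zan15]). *Deciding whether two satisfying assignments of a Boolean system are connected is PSPACE-complete, even if the variable–constraint incidence graph has bandwidth at most an absolute constant.*

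This is proved in [Zan15] for Nondeterministic Constraint Logic on cubic graphs of bounded bandwidth. The edge orientations are our variables, and the vertices are our constraints.

**Ramsey's Theorem.** We use its product form.

**Theorem 2.3** (see [GRS90, Section 5.1]). *For all positive integers $d,L,h,q$ there is an $M$ with the following property. If $|H_1|,\dots,|H_d|\ge M$, then every function on $\prod_i\binom{H_i}{L}$ with at most $q$ values is constant on $\prod_i\binom{H'_i}{L}$ for some subsets $H'_i\subseteq H_i$ of size $h$.*

## 3 Gap Amplification for Coloring Reconfiguration

Throughout the rest of the paper, $k\ge4$ is fixed.

**Theorem 3.1.** *Gap$_{k,2k-2}$ Coloring Reconfiguration is PSPACE-hard on graphs of bandwidth $O_k(1)$.*

Theorem 1.1 follows from this, Observation 2.1, and the algorithm of [CHJ11] for $k\le3$. We derive Theorem 3.1 from the next lemma.

**Lemma 3.2** (Gap amplification lemma). *Given a Boolean system, one can construct in polynomial time a graph $G$ consisting of disjoint gadgets of size $O_k(1)$: a gadget $\Gamma_x$ for each variable $x$, and a gadget $\Gamma_C$ for each constraint $C$. Every edge between different gadgets joins $\Gamma_x$ and $\Gamma_C$ for a variable $x$ of $C$. Each satisfying assignment $\sigma$ yields an efficiently computable $k$-coloring $c_\sigma$ of $G$, and each map $F\colon V(G)\to[2k-2]$ yields an assignment $\sigma_F$, such that the following hold.*

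1. *If $\sigma$ and $\sigma'$ are connected, then $\mathsf{cost}_G(c_\sigma\leftrightsquigarrow c_{\sigma'})\le k$.*
2. *The value $\sigma_F(x)$ depends only on the restriction of $F$ to $\Gamma_x$.*
3. *If $F=c_\sigma$, then $\sigma_F=\sigma$.*
4. *Let $C=(S,R)$ be a constraint. If $F$ is proper on the subgraph induced by $\Gamma_C\cup\bigcup_{x\in S}\Gamma_x$, then $\sigma_F$ satisfies $C$.*

### 3.1 Reduction and Completeness

Let $N\ge2$ be a constant depending only on $k$, to be fixed in Section 3.5.

**Constraint gadgets.** Let $C=(S,R)$ be a constraint. For $x\in S$, let $E_x$ be the set of pairs $e=(e^0,e^1)$ of elements of $R$ that agree outside $x$ and have $e^0_x=0$ and $e^1_x=1$. Note that $|E_x|\le4$.

For $e\in E_x$ and $t\in\{0,\dots,N\}$, let $e(t)\in\{0,\dots,N\}^S$ be the vector $Ne^0$ with its $x$-coordinate replaced by $t$. Let $\widetilde R$ consist of all points $N\rho$ with $\rho\in R$ and all points $e(t)$. Two points of $\widetilde R$ are *close* if they are equal, or if they differ in a single coordinate and there by $1$. Distinct close points have the form $e(t),e(t\pm1)$ for some $e$.

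The vertices of $\Gamma_C$ are all functions $u\colon\widetilde R\to[k]$. Two of them, $u$ and $u'$, are adjacent if
$$u(\tau)\ne u'(\tau')\quad\text{for all close }\tau,\tau'\in\widetilde R.$$

**Variable gadgets.** Let $\Gamma_x$ be a separate copy of the gadget of the trivial constraint $(\{x\},\{0,1\})$. Its vertices are the functions $u\colon\{0,\dots,N\}\to[k]$.

**Edges between gadgets.** Let $x\in S$. Each $u\in\Gamma_x$ has a *pullback* $u^C\in\Gamma_C$, given by $u^C(\tau)=u(\tau_x)$. Join $u$ to every neighbor of $u^C$ in $\Gamma_C$. This completes the description of $G$.

For a satisfying assignment $\sigma$ and a vertex $u$ in a gadget with variable set $S$, put $c_\sigma(u)=u(N\sigma|_S)$.

*Proof of Lemma 3.2(1).* We may assume that $\sigma$ and $\sigma'$ differ only in $x$, and that $\sigma(x)=0$. Let $\tau^t$ be $N\sigma$ with its $x$-coordinate replaced by $t$. For every gadget, the points $\tau^t|_S$ and $\tau^{t+1}|_S$ lie in $\widetilde R$ and are close. Define $c^t(u)=u(\tau^t|_S)$, so that $c^0=c_\sigma$ and $c^N=c_{\sigma'}$.

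We have $c^t(u)=c^t(u^C)$ for every pullback. So, by the definition of the edges, every map that agrees at each vertex with $c^t$ or with $c^{t+1}$ is proper. Hence we can pass from $c^t$ to $c^{t+1}$ by recoloring the vertices in any order. ∎

### 3.2 Colorings of Products of Cliques

Let $2\le r\le k$. An *$r$-tuple coloring* of a graph $X$ is a $(k+r-2)$-coloring $f$ of $X\times K_r$. We view it as assigning the tuple $(f(z,1),\dots,f(z,r))$ to each vertex $z$ of $X$. Properness means that a color occurring at two adjacent vertices occurs exactly once at each, and in the same position. In particular,

$$\text{a color that is repeated at }z\text{ does not occur at any neighbor of }z.\tag{$*$}$$

Call $z$ *plain* if its tuple repeats a color, and *rainbow* otherwise. A set of vertices is plain if all its members are. Tuple colorings can be pulled back along graph homomorphisms.

The next three lemmas hold for every $r$-tuple coloring.

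**Lemma 3.3** (Clique rule). *A vertex adjacent to all members of a plain $(k-1)$-clique is plain.*

*Proof.* Choose a repeated color at each member of the clique. By $(*)$, these $k-1$ colors are distinct and do not occur at the vertex. Only $r-1$ colors remain for its $r$ positions. ∎

**Lemma 3.4** (Triangle rule). *Let $q_1,\dots,q_k$ be a plain clique, and let $a,b,c\in[k]$ be distinct. Let $z_{ab},z_{bc},z_{ca}$ be a triangle in which each $z_{st}$ is adjacent to $q_u$ for all $u\notin\{s,t\}$. Then the triangle is plain.*

*Proof.* Let $\gamma_u$ be a color repeated at $q_u$, and let $D$ be the set of the other $r-2$ colors. By $(*)$, the vertex $z_{st}$ uses only the $r$ colors in $D\cup\{\gamma_s,\gamma_t\}$.

Suppose, say, that $z_{ab}$ is rainbow. Then it uses all of $D\cup\{\gamma_a,\gamma_b\}$, so the only color that $z_{bc}$ can repeat is $\gamma_c$. If $z_{bc}$ repeats no color, it uses all $r$ available colors. In either case $\gamma_c$ occurs at $z_{bc}$. Likewise $\gamma_c$ occurs at $z_{ca}$. These two vertices are adjacent, so neither repeats $\gamma_c$, and both are rainbow.

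Each color now has the same position in all of the three tuples that contain it. The colors of $D$ occupy $r-2$ positions. Any two of $\gamma_a,\gamma_b,\gamma_c$ occur in a common tuple, so they need three further positions. This is impossible. ∎

**Lemma 3.5.** *If the diagonal of $K_k^A$ is plain, then all of $K_k^A$ is plain.*

*Proof.* Assume $|A|\ge2$. For $v\in[k]^A$, let $Q_v$ be the clique of vectors $q_s=v+s\mathbf 1$ with $s\in[k]$. Suppose that $Q_v$ is plain, and fix $i\in A$. Let $z_{st}$ agree with $q_t$ in coordinate $i$ and with $q_s$ elsewhere. By Lemma 3.4, $z_{st}$ is plain for all $s\ne t$. Hence $Q_{v'}$ is plain whenever $v'$ differs from $v$ only in coordinate $i$. Starting from the diagonal, we reach every vector in this way. ∎

We now take $r=k$, so that there are $2k-2$ colors.

**Lemma 3.6.** *For every $(2k-2)$-coloring $g$ of $K_k^2$, exactly one of the following holds:*

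- *$g(\cdot,b)$ is injective for some $b$, in which case we put $\mathsf{dec}(g)=0$;*
- *$g(a,\cdot)$ is injective for some $a$, in which case we put $\mathsf{dec}(g)=1$.*

*Proof.* If both hold, the $2k-1$ vertices on the two lines have distinct colors. If neither holds, each of the $2k$ lines repeats a color. By $(*)$, that color occurs on no vertex outside the line, so these $2k$ colors are distinct. ∎

In particular, $(a,b)\mapsto a$ decodes to $0$, and $(a,b)\mapsto b$ decodes to $1$.

**Lemma 3.7.** *Let $g,g'$ be $(2k-2)$-colorings of $K_k^2$ such that $g(v)\ne g'(v')$ for all adjacent $v,v'$. Then $\mathsf{dec}(g)=\mathsf{dec}(g')$.*

*Proof.* Take two copies of $[k]$, and join any two vertices that carry different numbers. The tuples $g(\cdot,b)$ on the first copy and $g'(\cdot,b)$ on the second form a $k$-tuple coloring of this graph. By Lemma 3.3, one copy is plain if and only if the other is. ∎

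For a coloring $f$ of $K_k^A$ and a set $T\subseteq A$, define $f_T(a,b)=f(v)$, where $v$ equals $b$ on $T$ and $a$ elsewhere. Then $f_T$ is a coloring of $K_k^2$.

**Lemma 3.8** ([BG16]). *For every $(2k-2)$-coloring $f$ of $K_k^A$, there is an $i^*\in A$ such that, for all $T\subseteq A$, we have $\mathsf{dec}(f_T)=1$ if and only if $i^*\in T$.*

*Proof.* Call $T$ *selected* if $\mathsf{dec}(f_T)=1$. By Lemma 3.6, exactly one of $T$ and $A\setminus T$ is selected. We claim that exactly one part is selected in every partition $A=T_1\cup T_2\cup T_3$, where parts may be empty.

Let $g(a_1,a_2,a_3)$ be the color of the vector that equals $a_i$ on $T_i$. This is a coloring of $K_k^3$. A *line in direction $i$* is obtained by fixing the other two coordinates, and it is *diagonal* if they are equal. Thus $T_i$ is selected exactly when $g$ is injective on some diagonal line in direction $i$. The lines in direction $i$ form a $k$-tuple coloring of $K_k^2$. So if $T_i$ is selected, then $g$ is injective on at least two diagonal lines in direction $i$, by Lemma 3.3. If $T_i$ is not selected, then $g$ is injective on no line in direction $i$, by Lemma 3.5.

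*At least one part is selected.* Suppose that none is. Let $h(a,b)$ be a color repeated on the line $(a,b,\cdot)$. By $(*)$, $h$ is a coloring of $K_k^2$. By Lemma 3.6 and symmetry, we may assume that $h(\cdot,b)$ is injective for some $b$. For each $b'\ne b$, choose a color $\delta_{b'}$ repeated on the line $(\cdot,b',b')$. These $k-1$ colors are distinct by $(*)$.

Moreover, $\delta_{b'}\ne h(a,b)$ for all $a$. Indeed, $\delta_{b'}$ occurs at some $(a',b',b')$ with $a'\ne a$, while $h(a,b)$ occurs at some $(a,b,c)$ with $c\ne b'$, and these two vertices are adjacent. We have found $2k-1$ colors, a contradiction.

*At most one part is selected.* Suppose that $T_1$ and $T_2$ are. Choose $s\ne t$ such that both $\mu=g(\cdot,s,s)$ and $\nu=g(t,\cdot,t)$ are injective. The colors $\mu(a)$ for $a\ne t$ and $\nu(b)$ for $b\ne s$ are all distinct, so they exhaust the palette. Therefore $\mu(t)=\nu(b_0)$ for some $b_0\ne s$, and $\nu(s)=\mu(a_0)$ for some $a_0\ne t$.

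Take $c\notin\{s,t\}$. The vertex $(a_0,b_0,c)$ has neighbors of color $\mu(a)$ for every $a\ne a_0$ and of color $\nu(b)$ for every $b\ne b_0$. These include $\mu(t)=\nu(b_0)$ and $\nu(s)=\mu(a_0)$. So it has neighbors of every color, a contradiction. This proves the claim.

By the claim, $\emptyset$ is not selected, and a minimal selected set is a singleton $\{i^*\}$. No set avoiding $i^*$ is selected. Taking complements, every set containing $i^*$ is selected. ∎

### 3.3 Words and Loops

A *word with $n$ steps* is a sequence $w=(w_0,\dots,w_n)$ of colors in $[k]$. Words $w$ and $w'$ with $n$ and $n'$ steps are *compatible* if there is a lattice path from $(0,0)$ to $(n,n')$, increasing one coordinate by one in each step, such that $w_i\ne w'_j$ at every point $(i,j)$ of the path. In other words, two tokens can traverse the two words, moving one at a time, without ever standing on the same color.

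If one word ends with the color with which another begins, we concatenate them by identifying these two letters. Concatenations of compatible pairs are compatible. For a word $w$ that ends where it begins, $w^i$ denotes its $i$-fold concatenation.

**Lemma 3.9.** *Let $a\ne b$, $s\ne a$, $t\ne b$, and $(s,t)\ne(b,a)$. Then $(a,s,a)^i$ and $(b,t,b)^j$ are compatible for all $i,j\ge1$.*

*Proof.* By symmetry, assume $s\ne b$. The first token steps to $s$ if $t=a$, and otherwise stays at $a$. It is now outside $\{b,t\}$, so the second token can traverse its entire word. The first token then finishes. ∎

Put $o_a=(a,a+1,a)$. By Lemma 3.9, $o_a^i$ and $o_b^j$ are compatible whenever $a\ne b$.

**Lemma 3.10.** *There are words $w_{ab}$ from $a$ to $b$, for $a,b\in[k]$, with at most $11$ steps each and with $w_{aa}=o_a^5$, such that $w_{ab}$ and $w_{a'b'}$ are compatible whenever $a\ne a'$ and $b\ne b'$.*

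*Proof.* We first define a middle part $m_{ab}$.

- If $a=b$, let $m_{ab}=o_a$.
- If $a<b$, let $m_{ab}=(a,b)$.
- If $a>b$, let $m_{ab}=(a,c,b)$, where $c,c+1\notin\{a,b\}$. Such a $c$ exists unless $k=4$ and $b=a+2$ modulo $4$. In that case let $m_{ab}=(a,a+1,a+3,a+2)$.

When $a>b$, the letters of $m_{ab}$ are distinct, and no interior letter $d$ is next to the letter $d+1$.

We claim that $m_{ab}$ is compatible with $o_d$ whenever $d\notin\{a,b\}$. For $a=b$ this is Lemma 3.9, so let $a\ne b$. If $d$ does not occur in $m_{ab}$, the second token runs through $o_d$ while the first waits at an endpoint different from $d+1$. If $d$ occurs, the first token advances to the letter preceding $d$. The second moves to $d+1$, the first advances to the letter following $d$, and the second returns to $d$. The first token then finishes.

Define $w_{ab}=o_a^2\,m_{ab}\,o_b^2$, and let $a\ne a'$ and $b\ne b'$.

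If $(a',b')=(b,a)$, it suffices to show that $m_{ab}$ and $m_{ba}$ are compatible. The token with the longer word moves to an interior letter, the other makes its only step, and the former finishes.

Otherwise we may assume $b\ne a'$ by symmetry. Split the two words as
$$w_{ab}=o_a^2\cdot m_{ab}\cdot o_b\cdot o_b,\qquad w_{a'b'}=o_{a'}\cdot o_{a'}\cdot m_{a'b'}\cdot o_{b'}^2 .$$
Since $a'\notin\{a,b\}$ and $b\notin\{a',b'\}$, the four pairs of corresponding factors are compatible. ∎

The *loop graph* $Y$ has as its vertices the words $(a)$, $(a,s,a)$, and $o_a^5$, where $a\ne s\in[k]$. Compatible words are adjacent. It contains the two $k$-cliques
$$Y_0=\{(a):a\in[k]\},\qquad Y_1=\{o_a^5:a\in[k]\}.$$

**Lemma 3.11** (Loop lemma). *In every $r$-tuple coloring of $Y$, if $Y_0$ or $Y_1$ is plain, then all of $Y$ is plain.*

*Proof.* The word $(u)$ is compatible with every word avoiding $u$. All other adjacencies used below come from Lemma 3.9.

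Suppose that $Y_0$ is plain. Apply Lemma 3.4 with $q_u=(u)$ and $z_{st}=(s,t,s)$. It shows that every word $(s,t,s)$ is plain. The word $o_a^5$ is adjacent to the clique $\{o_b:b\ne a\}$, so it is plain by Lemma 3.3.

Suppose that $Y_1$ is plain. We apply Lemma 3.3 three times. First, every $o_a$ is plain, being adjacent to $\{o_b^5:b\ne a\}$. Next, fix $a$ and let $y=(a-1,a+1,a-1)$. Since $k\ge4$, the word $y$ is adjacent to $\{o_b:b\ne a-1\}$, so it is plain. Finally, $(a)$ is adjacent to the $(k-1)$-clique $\{y\}\cup\{o_b:b\ne a-1,a\}$, so it is plain. Thus $Y_0$ is plain, and the first case applies. ∎

### 3.4 Plans and Scripts

Fix a constraint $C=(S,R)$, possibly the trivial constraint of a variable, and put $L=55$. We now describe vertices of $\Gamma_C$ without specifying the times at which their colors change.

**Plans.** We use words whose letters are vectors in $[k]^{E_x}$. Compatibility is defined as before, with "different" meaning "different in every coordinate." This condition is vacuous if $E_x=\emptyset$.

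A *plan* $p$ consists of a vector $p_\circ\in[k]^R$ and, for each $x\in S$, a word $p_x$ with at most $L$ steps that leads from $(p_\circ(e^0))_{e\in E_x}$ to $(p_\circ(e^1))_{e\in E_x}$. Plans $p$ and $p'$ are *adjacent* if $p_\circ$ and $p'_\circ$ differ in every coordinate and $p_x$ is compatible with $p'_x$ for each $x$.

A *timing* is a family $I=(I_x)_{x\in S}$ of $L$-element subsets of $[N]$. A plan and a timing define a vertex $p[I]$ of $\Gamma_C$ as follows. Pad each $p_x$ to exactly $L$ steps by repeating its last letter. For $\rho\in R$ and $e\in E_x$, set
$$p[I](N\rho)=p_\circ(\rho),\qquad p[I](e(t))=\text{the $e$-coordinate of letter number }|I_x\cap[t]|\text{ of }p_x .$$
The two rules agree at $t=0$ and $t=N$.

**Lemma 3.12.** *Let $p,p'$ be adjacent plans, and let $H_x\subseteq[N]$ have at least $2L$ elements for each $x\in S$. Then there are timings $I,I'$ with $I_x,I'_x\subseteq H_x$ such that $p[I]$ and $p'[I']$ are adjacent in $\Gamma_C$.*

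*Proof.* Fix $x$. The padded words remain compatible, so take a witnessing lattice path from $(0,0)$ to $(L,L)$. Assign its $2L$ steps, in order, to increasing elements of $H_x$. Let $I_x$ and $I'_x$ be the sets of elements assigned to the steps in the first and the second coordinate, respectively.

For every $t$, the point $z(t)=(|I_x\cap[t]|,|I'_x\cap[t]|)$ lies on the path. If $|t-t'|\le1$, then $z(t)$ and $z(t')$ differ in at most one coordinate. Hence $(|I_x\cap[t]|,|I'_x\cap[t']|)$ equals $z(t)$ or $z(t')$. It follows that $p[I](e(t))\ne p'[I'](e(t'))$ for every $e\in E_x$. Also, $p[I](N\rho)\ne p'[I'](N\rho)$ for every $\rho\in R$. This covers all pairs of close points. ∎

**Scripts.** A *script* $\Phi$ on a finite nonempty index set $A$ consists of a map $\lambda\colon R\to A$ and, for each $x\in S$, a list of at most five *instructions* $(J,i,j)$, where $J\subseteq E_x$ and $i,j\in A$. Each list must be legal in the following sense.

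- Initially, each $e\in E_x$ holds the index $\lambda(e^0)$.
- An instruction $(J,i,j)$ requires all $e\in J$ to hold $i$, and makes them hold $j$.
- At the end, each $e\in E_x$ holds $\lambda(e^1)$.

For $v\in[k]^A$, define the plan $p=\Phi(v)$ by $p_\circ=v\circ\lambda$, with $p_x$ the concatenation of one block for each instruction in the list of $x$. In the block for $(J,i,j)$, all coordinates in $J$ follow the word $w_{v_iv_j}$ simultaneously. Every other coordinate stays at $v_h$, where $h$ is the index it holds. An empty list gives a word with no steps. Each $p_x$ has at most $5\cdot11=L$ steps.

By Lemma 3.10, applied block by block, $\Phi$ maps adjacent vertices of $K_k^A$ to adjacent plans.

An instruction $(J,i,i)$ is *idle*. Suppose that one idle instruction of $\Phi$ is distinguished. For a word $y\in V(Y)$ with $y_0=v_i$, let $\Phi(v;y)$ be the plan obtained by using $y$ instead of $w_{v_iv_i}$ in that block. If $v,v'$ are adjacent and $y,y'$ are adjacent, then so are $\Phi(v;y)$ and $\Phi(v';y')$. Writing $\Phi^-$ for the script with that instruction deleted, we have
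$$\Phi(v;y)=\Phi^-(v)\ \text{ if }y\in Y_0,\qquad \Phi(v;y)=\Phi(v)\ \text{ if }y\in Y_1.\tag{3.1}$$

Let $\mathcal P_C$ be the graph of all plans of the form $\Phi(v)$ or $\Phi(v;y)$, with the adjacency defined above.

A script is *binary* if its index set is $\{0,1\}$. We then write $v=(a,b)$ for $(v_0,v_1)$. For a script $\Phi$ on $A$ and a set $T\subseteq A$, let $\Phi_T$ be the binary script obtained by renaming the indices in $T$ to $1$ and all others to $0$.

For each $x\in S$ we single out two binary scripts. Both have $\lambda(\rho)=\rho_x$, and both have empty lists for all variables other than $x$.

- $\mathsf{Sim}_x$ has the single instruction $(E_x,0,1)$.
- $\mathsf{Seq}_x$ has the instructions $(\{e\},0,1)$ for $e\in E_x$, in a fixed order.

**Decoding.** For the rest of this subsection, fix a $(2k-2)$-coloring $f$ of $\mathcal P_C$. For every script $\Phi$ on $A$, the map $f\circ\Phi$ is a coloring of $K_k^A$, and $(f\circ\Phi)_T=f\circ\Phi_T$. For binary $\Phi$, we abbreviate $\mathsf{dec}(f\circ\Phi)$ to $\mathsf{dec}(\Phi)$.

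**Lemma 3.13.** *Deleting an idle instruction from a binary script $\Phi$ does not change $\mathsf{dec}(\Phi)$.*

*Proof.* By symmetry, let the instruction be $(J,1,1)$. The map
$$(y,a)\longmapsto f\bigl(\Phi((a,y_0);y)\bigr)$$
is a $k$-tuple coloring of $Y$. By (3.1) and Lemma 3.6, $Y_1$ is plain if and only if $\mathsf{dec}(\Phi)=1$, and $Y_0$ is plain if and only if $\mathsf{dec}(\Phi^-)=1$. Now apply Lemma 3.11. ∎

**Lemma 3.14.** *For every $x\in S$, we have $\mathsf{dec}(\mathsf{Sim}_x)=\mathsf{dec}(\mathsf{Seq}_x)$.*

*Proof.* Let $\Phi,\Phi'$ be these two scripts, in either order. Define a script $\Theta$ on $\{0,\star,1\}$ with the same map $\lambda$. Its list for $x$ consists of the instructions of $\Phi$, with $(J,0,1)$ changed to $(J,0,\star)$, followed by those of $\Phi'$, with $(J,0,1)$ changed to $(J,\star,1)$. This list is legal and has at most five instructions. The other lists are empty.

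Let $i^*$ be the index that Lemma 3.8 gives for $f\circ\Theta$. The script $\Theta_{\{\star,1\}}$ is $\Phi$ followed by idle instructions, and $\Theta_{\{1\}}$ is $\Phi'$ preceded by idle instructions. By Lemma 3.13,
$$\mathsf{dec}(\Phi)=1\iff i^*\in\{\star,1\},\qquad \mathsf{dec}(\Phi')=1\iff i^*=1 .$$
Hence $\mathsf{dec}(\Phi')\le\mathsf{dec}(\Phi)$. The other order gives the reverse inequality. ∎

**Lemma 3.15.** *The vector $(\mathsf{dec}(\mathsf{Sim}_x))_{x\in S}$ belongs to $R$.*

*Proof.* Let $\Psi$ be the script on the index set $R$ in which $\lambda$ is the identity and the list of $x$ consists of $(\{e\},e^0,e^1)$ for $e\in E_x$, in the fixed order. Lemma 3.8, applied to $f\circ\Psi$, gives an element $\rho^*\in R$.

Fix $x$ and let $T=\{\rho\in R:\rho_x=1\}$. The script $\Psi_T$ is $\mathsf{Seq}_x$ together with idle instructions in the lists of the other variables. By Lemmas 3.13 and 3.14,
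$$\rho^*_x=\mathsf{dec}(\Psi_T)=\mathsf{dec}(\mathsf{Seq}_x)=\mathsf{dec}(\mathsf{Sim}_x).\qquad∎$$

### 3.5 Putting It Together: Proof of Theorem 3.1

**Choice of $N$.** Let $P=O_k(1)$ bound the number of plans of any constraint, and put $q=(2k-2)^{kP}$. Let $M$ be large enough for Theorem 2.3 with parameters $(d,L,2L,q)$, for all $d\le3$. Let $N$ be large enough for it with parameters $(1,L,M,q)$.

**Removing the timings.** Let $F$ be any function on $V(G)$ with at most $(2k-2)^k$ values. We need this generality in Section 4. We apply Theorem 2.3 to the map that sends a timing $I$ to the vector $(F(p[I]))_p$ indexed by all plans.

For each variable $x$, let $H_x$ be the lexicographically first $M$-element subset of $[N]$ such that, for every plan $p$ of $\Gamma_x$, the value $F(p[I])$ is the same for all timings inside $H_x$. Denote this value by $F_x(p)$. The function $F_x$ depends only on the restriction of $F$ to $\Gamma_x$. Write $\mathcal P_x$ for the graph $\mathcal P_C$ of the trivial constraint of $x$.

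For each constraint $C=(S,R)$, choose subsets $H_{C,x}\subseteq H_x$ of size $2L$, for $x\in S$, such that, for every plan $p$ of $C$, the value $F(p[I])$ is the same for all timings with $I_x\subseteq H_{C,x}$. Denote this value by $F_C(p)$.

**Claim 3.16.**

1. *If $p,p'\in\mathcal P_C$ are adjacent, then $F_C(p)$ and $F_C(p')$ are the values of $F$ at the ends of an edge of $\Gamma_C$. The same holds for $\mathcal P_x$, $F_x$, and $\Gamma_x$.*
2. *If $x\in S$ and $v,v'$ are adjacent in $K_k^2$, then $F_x(\mathsf{Sim}_x(v))$ and $F_C(\mathsf{Sim}_x(v'))$ are the values of $F$ at the ends of an edge between $\Gamma_x$ and $\Gamma_C$. Here each script $\mathsf{Sim}_x$ is that of the respective gadget.*

*Proof.* The first part is Lemma 3.12. For the second, that lemma gives timings $I,I'$ inside the sets $H_{C,\cdot}$ for which $\mathsf{Sim}_x(v)[I]$ and $\mathsf{Sim}_x(v')[I']$ are adjacent in $\Gamma_C$.

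Let $v=(a,b)$. The function $\mathsf{Sim}_x(v)[I]$ equals $a$ wherever $\tau_x=0$ and equals $b$ wherever $\tau_x=N$. Along every $e\in E_x$ it follows $w_{ab}$ with timing $I_x$. So it is the pullback of the vertex $\mathsf{Sim}_x(v)[I_x]$ of $\Gamma_x$. That vertex is therefore adjacent to $\mathsf{Sim}_x(v')[I']$ in $G$. Its value is $F_x(\mathsf{Sim}_x(v))$, because $I_x\subseteq H_x$. ∎

*Proof of Lemma 3.2(2)–(4).* Let $F\colon V(G)\to[2k-2]$. If $F$ is proper on $\Gamma_x$, then $F_x$ is a coloring of $\mathcal P_x$ by Claim 3.16, and we set
$$\sigma_F(x)=\mathsf{dec}(F_x\circ\mathsf{Sim}_x).$$
Otherwise we set $\sigma_F(x)=0$. Item 2 is immediate.

If $F=c_\sigma$, then $F_x(\mathsf{Sim}_x(a,b))$ equals $a$ when $\sigma(x)=0$ and equals $b$ when $\sigma(x)=1$. This gives item 3.

Under the hypothesis of item 4, Claim 3.16 shows that $F_C$ is a coloring of $\mathcal P_C$. It also shows that $F_x\circ\mathsf{Sim}_x$ and $F_C\circ\mathsf{Sim}_x$ satisfy the hypothesis of Lemma 3.7. Thus $\sigma_F(x)=\mathsf{dec}(F_C\circ\mathsf{Sim}_x)$ for all $x\in S$. By Lemma 3.15, $\sigma_F$ satisfies $C$. ∎

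*Proof of Theorem 3.1.* Take a Boolean system with satisfying assignments $\sigma^{\mathsf{ini}},\sigma^{\mathsf{tar}}$ as in Theorem 2.2. Output $G$ together with $c_{\sigma^{\mathsf{ini}}}$ and $c_{\sigma^{\mathsf{tar}}}$. The graph $G$ arises from the incidence graph by replacing each node with $O_k(1)$ vertices, so its bandwidth is $O_k(1)$.

If the two assignments are connected, the cost is at most $k$ by Lemma 3.2(1).

Conversely, let $F^{(1)},\dots,F^{(T)}$ be a reconfiguration sequence of $(2k-2)$-colorings between the two colorings. Consider the assignments $\sigma_{F^{(1)}},\dots,\sigma_{F^{(T)}}$. They are satisfying by item 4. They lead from $\sigma^{\mathsf{ini}}$ to $\sigma^{\mathsf{tar}}$ by item 3. Consecutive ones differ in at most one variable, by item 2 and the disjointness of the gadgets. Hence $\sigma^{\mathsf{ini}}$ and $\sigma^{\mathsf{tar}}$ are connected. ∎

## 4 PSPACE-hardness on Graphs of Small Chromatic Number

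We show that Observation 2.1 is optimal for every $r$.

**Theorem 4.1.** *For $2\le r\le k$, Gap$_{k,k+r-2}$ Coloring Reconfiguration is PSPACE-hard on $r$-colorable graphs of bandwidth $O_k(1)$, even when an $r$-coloring is given.*

**Reduction.** Take $G$ from the proof of Theorem 3.1 and output $G\times K_r$, which is $r$-colored by its second coordinate. Encode a satisfying assignment $\sigma$ by the $k$-coloring $(u,i)\mapsto c_\sigma(u)$.

**Correctness.** A recoloring of a vertex $u$ of $G$ is simulated by recoloring its $r$ copies one at a time. This proves completeness.

For soundness, view a $(k+r-2)$-coloring $F$ of $G\times K_r$ as an $r$-tuple coloring of $G$. In each gadget, the $k$ constant functions form a clique. Call $F$ *grounded* if all these cliques are plain.

The initial coloring is grounded, since its tuples are constant and $r\ge2$. A step changes the tuple of only one vertex of $G$. If that vertex is a constant function, the other $k-1$ constant functions of its gadget remain plain, so it remains plain by Lemma 3.3. Hence every coloring reachable from the initial one is grounded.

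Apply the construction of Section 3.5 to the tuple-valued function $F$. By Claim 3.16, $F_C$ and $F_x$ are $r$-tuple colorings of $\mathcal P_C$ and $\mathcal P_x$.

**Claim 4.2.** *If $F$ is grounded, then all vertices of each $\mathcal P_C$ and each $\mathcal P_x$ are plain.*

*Proof.* First let $\Phi$ be a script with a single index, so that all its instructions are idle. We show that its $k$ plans are plain, by induction on the number of instructions. If there are no instructions, the plans give constant functions under every timing, and so they are plain. Otherwise distinguish one instruction, and pull the tuple coloring back along the homomorphism $y\mapsto\Phi(y_0;y)$ defined on $Y$. By (3.1) and induction, $Y_0$ is plain. By Lemma 3.11, so is $Y_1$, which is mapped onto the plans of $\Phi$.

Next let $\Phi$ be a script on any index set $A$. On the diagonal of $K_k^A$, it agrees with the script obtained by merging all indices into one. So the diagonal is mapped to plain plans. By Lemma 3.5, every plan $\Phi(v)$ is plain.

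Finally, consider a plan $\Phi(v;y)$ with distinguished instruction $(J,i,i)$. The homomorphism
$$y'\longmapsto\Phi\bigl(v+(y'_0-v_i)\mathbf 1;\,y'\bigr)$$
defined on $Y$ sends $y$ to this plan. By (3.1) and the previous paragraph, it sends $Y_1$ to plain plans. Lemma 3.11 completes the proof. ∎

*Proof of Theorem 4.1.* For a grounded $F$, let $f_C(p)$ and $f_x(p)$ be the least repeated colors of the tuples $F_C(p)$ and $F_x(p)$. They exist by Claim 4.2. By Claim 3.16 and $(*)$, the maps $f_C$ and $f_x$ are proper colorings, with at most $k+r-2\le2k-2$ colors. For the same reason, $f_x\circ\mathsf{Sim}_x$ and $f_C\circ\mathsf{Sim}_x$ satisfy the hypothesis of Lemma 3.7.

Put $\sigma_F(x)=\mathsf{dec}(f_x\circ\mathsf{Sim}_x)$. By Lemmas 3.7 and 3.15, $\sigma_F$ is a satisfying assignment. Its value at $x$ depends only on the tuples on $\Gamma_x$, and the encoding of $\sigma$ decodes to $\sigma$. As in the proof of Theorem 3.1, a sequence of $(k+r-2)$-colorings between the two encodings shows that the two assignments are connected. ∎

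## 5 Further Consequences

### 5.1 Kempe Changes

A *Kempe change* exchanges two colors on one connected component of the subgraph induced by those two colors. A single-vertex recoloring is a special case.

**Corollary 5.1.** *It is PSPACE-hard to distinguish pairs of $k$-colorings that are joined by Kempe changes using $k$ colors from pairs that are not joined by Kempe changes using $2k-3$ colors. Every pair is joined by Kempe changes using $2k-2$ colors.*

*Proof.* A Kempe change on colors $i,j$ can be simulated by single-vertex recolorings with one spare color. Within the component, move the vertices of color $i$ to the spare color, then those of color $j$ to $i$, and then the parked vertices to $j$. So the hardness follows from Theorem 3.1.

For the upper bound, park $k-2$ classes of the initial coloring on the spare colors. The remaining two classes $V_1,V_2$ induce a bipartite graph. All $k$-colorings of a bipartite graph are joined by Kempe changes, a known fact (see [Moh07]) whose proof we recall. If $v\in V_1$ has color $c\ne1$, the change on colors $1,c$ at $v$ increases the number of vertices of $V_1$ with color $1$. Once all of $V_1$ has color $1$, all of $V_2$ can be moved to color $2$.

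We can therefore reach the target coloring on $V_1\cup V_2$. It remains to give the parked vertices their target colors, one at a time. ∎

### 5.2 Spare Colors and Monochromatic Edges Together

Because the decoding is local, it combines with the following consequence of the Reconfiguration Inapproximability Hypothesis and its proof.

**Theorem 5.2** ([Ohs23] with [HO24a, GKMRW25]). *There are constants $\varepsilon_0>0$ and $\Delta$ for which the following is PSPACE-hard. Given a 3-CNF formula in which each variable occurs at most $\Delta$ times, and two satisfying assignments, distinguish the case that they are connected from the case that every sequence of flips between them contains an assignment violating more than an $\varepsilon_0$-fraction of the clauses.*

**Corollary 5.3.** *There is an $\varepsilon=\varepsilon(k)>0$ for which it is PSPACE-hard to distinguish, given two $k$-colorings of a graph $G$, between the following cases.*

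- *They are joined by a reconfiguration sequence of $k$-colorings.*
- *Every sequence of maps $V(G)\to[2k-2]$ that joins them by single-vertex changes contains a map under which more than an $\varepsilon$-fraction of the edges are monochromatic.*

*Proof.* Apply Lemma 3.2 to an instance of Theorem 5.2 with $m$ clauses, after discarding unused variables. Then $G$ has $O_k(m)$ edges. Completeness is item 1.

In the negative case, items 2 and 3 show that every sequence contains a map $F$ for which $\sigma_F$ violates more than $\varepsilon_0m$ clauses. For each violated clause, the subgraph in item 4 contains a monochromatic edge. An edge lies in at most $\Delta$ of these subgraphs. So more than $\varepsilon_0m/\Delta$ edges are monochromatic. ∎

### 5.3 Lengths of Reconfiguration Sequences

The same threshold appears unconditionally in the lengths of sequences.

**Corollary 5.4.** *For infinitely many $n$, there is an $n$-vertex graph with two $k$-colorings that can be joined using $k$ colors, but for which every sequence of $(2k-2)$-colorings joining them has length $2^{n^{\Omega(1)}}$. With $2k-1$ colors, $2n$ steps suffice.*

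*Proof.* Gopalan et al. [GKMP09] constructed 3-CNF formulas on $m$ variables, for infinitely many $m$, with two connected satisfying assignments that need $2^{m^{\Omega(1)}}$ flips to be joined. Lemma 3.2 turns such a formula into a graph with $m^{O(1)}$ vertices. It also decodes every sequence of $(2k-2)$-colorings into a sequence of satisfying assignments that is no longer. The last statement is Observation 2.1. ∎
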